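\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[teo]{Definition}
\newtheorem{remark}[teo]{Remark}
\newcommand{\dd}{i\partial\bar\partial}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\ep}{\varepsilon}
\newcommand{\ho}{\hat\omega}
\newcommand{\bS}{\bar S}
\DeclareMathOperator{\Ca}{Ca}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{On Eguchi--Hanson bubbling along the Calabi flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
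Consider a compact K\"ahler surface which degenerates equivariantly to a nodal orbifold of constant scalar curvature whose reduced automorphism group is a torus. We prove that the Calabi flow converges to this orbifold from every initial metric. An Eguchi--Hanson space bubbles off at each node, and the curvature is asymptotic to an explicit multiple of $\sqrt t$. This happens on the projective plane blown up at four points, three of them collinear.
\end{abstract}

\maketitle

\section{Introduction}

This paper describes how the Calabi flow
\begin{equation}\label{flow}
\partial_t\omega=\dd S(\omega)
\end{equation}
can become singular at infinite time on a compact K\"ahler surface. Donaldson \cite{D1} conjectured that, in a class without extremal metrics, the flow should converge to a degeneration of the manifold, possibly a singular one. We prove this for surfaces with a nodal degeneration of constant scalar curvature (cscK for short), and we find the exact rate at which the singularities form.

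We first fix the setting. Let $\X$ be a smooth complex threefold and $s:\X\to\CC$ a proper holomorphic map with connected fibres $X_s$. Let $T$ be a compact torus whose complexification acts on $\X$, so that $s$ transforms by a nontrivial character. For $a$ in the Lie algebra $\mathfrak t$, denote by $V_a$ the holomorphic vector field whose imaginary part generates $a$, and by $\lambda_a$ the time one flow of $\re V_a=\frac12(V_a+\bar V_a)$. Then
\[
s\circ\lambda_a=e^{-\chi(a)}s
\]
for some nonzero $\chi\in\mathfrak t^*$, and all the fibres with $s\ne0$ are isomorphic to $X:=X_1$.

\begin{definition}\label{def}
We call $\X$ a \emph{nodal cscK degeneration} of $X$, with its K\"ahler class $\Omega$, if the following hold.
\begin{itemize}
\item[(i)] The critical points of $s$ are nondegenerate. We denote them by $p_1,\dots,p_n\in X_0$ and assume $n\ge1$. Thus $X_0$ is an orbifold with singularities $\CC^2/\pm1$.
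\item[(ii)] There is an invariant closed real $(1,1)$-form $\Theta$ on $\X$, admitting a moment map, with $[\Theta|_X]=\Omega$. The class $[\Theta|_{X_0}]$ contains a $T$-invariant cscK orbifold metric $\omega_o$.
\item[(iii)] The action identifies $\mathfrak t$ with the space of Killing potentials of $\omega_o$ modulo constants.
\end{itemize}
\end{definition}

We give $\mathfrak t$ the $L^2(\omega_o)$ inner product of the Killing potentials of mean zero, and write $|\chi|$ for the dual norm. We write $\M$ for the K-energy and $\Ca=\int(S-\bS)^2d\mu$ for the Calabi energy, where $\bS$ is the average of $S$. Our main result is the following.

\begin{teo}\label{main}
Suppose that $(X,\Omega)$ has a nodal cscK degeneration. Then there are constants $c_1,\dots,c_n>0$, with $\sum c_j=1$, such that every solution $\omega(t)$ of \eqref{flow} in $\Omega$ behaves as follows when $t\to\infty$.
\begin{itemize}
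\item[(1)] $(X,\omega(t))$ converges to $(X_0,\omega_o)$ in the Gromov--Hausdorff sense. Away from the nodes, the metrics and complex structures converge smoothly.
\item[(2)] At each node the rescaled metrics $\sqrt t\,\omega(t)$ converge smoothly, in the pointed sense, to an Eguchi--Hanson metric on the affine quadric. Moreover
\[
\frac1t\max_X|\Rm(\omega(t))|^2\longrightarrow\frac{48\pi^2|\chi|^2}{\min_jc_j}.
\]
\item[(3)] $\M$ is bounded below on $\Omega$, and
\[
t\,\big(\M(\omega(t))-\inf\M\big)\longrightarrow|\chi|^{-2},\qquad t^2\Ca(\omega(t))\longrightarrow|\chi|^{-2}.
\]
\end{itemize}
\end{teo}

No symmetry or smallness is required of the initial metric, and none of the limits depends on it.

Let us place this among earlier results. Chen--Li--Wang--Zheng \cite{CLWZ} have proved that the flow exists for all time on every compact K\"ahler surface, although it can blow up in finite time in high dimension \cite{O}. They show that every flow converges when the class is adjacent to a \emph{smooth} cscK surface; for smooth limits see also Chen--Sun \cite{CS} and Lam \cite{La}. When there is no smooth minimizing limit, they show that the sum of curvature and diameter is unbounded, and they leave open the construction of the singular limit \cite[\S1.5]{CLWZ}.

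Sz\'ekelyhidi \cite{Sz} described a singular limit for symmetric metrics on a ruled surface, and Chen--He \cite{CH} showed that ALE spaces model curvature blow-up when the Sobolev constant is bounded. The closest work is that of Li--Wang--Zheng \cite{LWZ2}. For initial energy below a threshold, they obtain an orbifold limit and realize it in a test configuration, provided that the class lies in the \emph{controlled cone}
\begin{equation}\label{cone}
c_1(X)\cdot\Omega>0,\qquad 3\,c_1(X)^2\,\Omega^2>2\,(c_1(X)\cdot\Omega)^2 .
\end{equation}
Theorem \ref{main} needs neither \eqref{cone} nor an energy threshold. To our knowledge it also gives the first blow-up rate for the flow on a surface. Its scope is limited in another direction: the degeneration is assumed to exist, and we do not treat worse singularities, non-abelian automorphism groups or K-unstable classes.

The hypotheses are met by a very simple surface, in classes violating \eqref{cone}.

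\begin{teo}\label{example}
Let $X$ be the blow-up of $\PP^2$ at four points $q_1,\dots,q_4$, where $q_1,q_3,q_4$ lie on a line that misses $q_2$. For every small $\alpha>0$ there are $\beta,\gamma=2\alpha+O(\alpha^2)$ such that the K\"ahler class
\[
\Omega_\alpha=2\pi\big(H-\beta E_1-\gamma E_2-\alpha E_3-\alpha E_4\big)
\]
has a nodal cscK degeneration with one node. Every Calabi flow in $\Omega_\alpha$ satisfies $t^{-1/2}\max|\Rm|\to K_\alpha$, where $K_\alpha=24+O(\alpha)$.
\end{teo}

The proof is a parabolic Kummer construction. Static versions are due to Arezzo--Pacard \cite{AP} for resolutions, and to Spotti \cite{Sp} and Biquard--Rollin \cite{BR} for smoothings. When the orbifold has vector fields the gluing is obstructed. For resolutions by Ricci-flat models of size $\ep$, Arezzo--Lena--Mazzieri \cite{ALM} identified the obstruction as a balancing condition, which on surfaces appears at order $\ep^4$. Proposition \ref{energy} is the corresponding computation for a smoothing: the K-energy of the glued metric exceeds its limit by $\pi^2\ep^4$ to leading order. This term cannot be balanced, and it drives $\ep$ to zero.

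Obstructions play a similar role for the Ricci flow in \cite{BK,DO}; see also \cite{Lo}. Instead of inverting a parabolic operator, we use the K-energy as a Lyapunov function, as in the modulation theory of solitary waves \cite{W}. This is possible because the Ricci-flatness of the model keeps the Ricci curvature of the glued metrics bounded. We then reach all initial metrics by deforming them, as is done in \cite{LWZ1} for smooth limits.

\smallskip
\noindent\textbf{Structure of the paper.} Section 2 contains general estimates for the flow and some facts on the Eguchi--Hanson metric. In Section 3 we build the glued metrics and study their K-energy and their linearized operator. Section 4 treats flows starting near them (Proposition \ref{stab}). Section 5 completes the proof of Theorem \ref{main}, and Section 6 proves Theorem \ref{example}.

\section{Notations and preliminaries}

\subsection{The scalar curvature and the flow}
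For $\omega=ig_{j\bar k}dz^j\wedge d\bar z^k$ we put
\[
\Delta=g^{j\bar k}\partial_j\partial_{\bar k},\qquad S=g^{j\bar k}R_{j\bar k},\qquad d\mu=\omega^2/2,\qquad \D v=\bar\partial\nabla^{1,0}v .
\]
A Killing potential is a real function with $\D v=0$. The quantity $|\Rm|^2=R_{abcd}R^{abcd}$ refers to the Riemannian metric $\omega(\cdot,J\cdot)$. Brackets denote real parts of Hermitian products, and $\|\cdot\|_p$ is the $L^p$ norm. The K-energy is defined by $d\M_\omega(v)=-\int v(S-\bS)d\mu$, so $\frac d{dt}\M=-\Ca$ along the flow. On surfaces $\Ca$ is scale invariant.

A variation $\omega'=\dd u$ gives
\begin{equation}\label{var}
S'=-\D^*\D u+\langle\partial S,\partial u\rangle,\qquad d\mu'=\Delta u\,d\mu,\qquad \Ca'=-2\int\langle\D S,\D u\rangle d\mu .
\end{equation}
For real functions we also have the Bochner identity
\begin{equation}\label{boch}
\int\langle\D u,\D v\rangle d\mu=\int\big(\Delta u\,\Delta v-\re\Ric(\nabla^{1,0}u,\nabla^{0,1}v)\big)d\mu .
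\end{equation}

We use two results on the flow.
\begin{itemize}
\item[(F1)] On a compact K\"ahler surface, \eqref{flow} has a unique smooth solution on $[0,\infty)$ for every smooth initial metric \cite[Theorem 1.1]{CLWZ}.
\item[(F2)] If $|\Rm|\le K$ on $X\times[t-K^{-2},t]$, then $|\nabla^k\Rm|\le C_kK^{1+k/2}$ at time $t$, with universal constants $C_k$ (\cite{St}; see also \cite[\S2.2]{LWZ1}).
\end{itemize}
On bounded time intervals the solutions depend smoothly on their initial data, by standard parabolic theory. The first assertion of the next lemma is due to Calabi--Chen \cite{CC}.

\begin{lemma}\label{compare}
Let $\omega^\sigma(t)$, $0\le\sigma\le1$, be the flows issuing from a segment of metrics in one class. Choose potentials with $\partial_t\Phi^\sigma=S-\bS$, and put $u=\partial_\sigma\Phi^\sigma$. Then $\|u(t)\|_2$ is bounded uniformly in $\sigma$ and $t$. If $\Ca(\omega^0(t))=O(t^{-2})$, then $\Ca(\omega^\sigma(t))\le Ct^{-2}\log t$ for all $\sigma$ and all $t\ge2$.
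\end{lemma}

\begin{proof}
By \eqref{var}, $\frac d{dt}\|u\|_2^2=-2\|\D u\|_2^2$ and $\frac d{dt}\Ca=-2\|\D S\|_2^2$. Fix $t_1\ge2$ and let $I(\sigma)=\int_0^{t_1}t\Ca(\omega^\sigma(t))\,dt$. Integrating by parts in $t$ gives $\int_0^{t_1}t^2\|\D S\|_2^2\,dt\le I$. Hence
\[
|I'(\sigma)|\le2\int_0^{t_1}t\,\|\D S\|_2\|\D u\|_2\,dt\le\sqrt{2I}\,\|u(0)\|_2 .
\]
Since $I(0)\le C\log t_1$, we get $I(\sigma)\le C\log t_1$. As $\Ca$ decreases, $t_1^2\Ca(\omega^\sigma(t_1))\le2I(\sigma)$.
\end{proof}

\subsection{Regularity forwards and backwards in time}
The first lemma is a local form of the smoothing of continuous metrics by the flow; compare \cite{HZ}.

\begin{lemma}\label{forward}
There is $\kappa_0>0$ with the following property. Let $g(t)$, $0\le t\le t_1\le1$, be a smooth solution of \eqref{flow} on the unit ball of $\CC^2$, with $|g_{j\bar k}-\delta_{jk}|\le\kappa_0$.
\begin{itemize}
\item[(a)] If $t_1=1$, then $|\partial^kg(0,1)|\le C_k$ for every $k$.
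\item[(b)] If $\|g(0)\|_{C^4}\le\Lambda$, then $|\partial g(0,t_1)|\le C(\Lambda)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $f=g-\delta$ and let $\Delta_0$ be the flat Laplacian. By the K\"ahler symmetries the flow reads
\[
(\partial_t+\Delta_0^2)f=O(\kappa_0)\,\partial^4f+P .
\]
Here $P$ is a sum of products $\prod\partial^{j_i}f$, with bounded coefficients, $\sum j_i=4$ and at least two factors. Fix $p>8$. On balls of radius between $1/2$ and $1$, the Gagliardo--Nirenberg inequality gives
\[
\|\partial^jf\|_{4p/j}\le C\kappa_0^{1-j/4}(\|\partial^4f\|_p+\kappa_0)^{j/4}.
\]
So the right hand side of the equation has $L^p$ norm at most $C\kappa_0(\|\partial^4f\|_p+1)$ at each time.

Let $Q_r=B_r\times[1-r,1]$ in case (a), and $Q_r=B_r\times[0,t_1]$ in case (b). Let $F(r)$ be the $L^p(Q_r)$ norm of $|\partial_tf|+|\partial^4f|$. The local $L^p$ estimate for $\partial_t+\Delta_0^2$ \cite{So} gives, for $\frac12\le r<r'<1$,
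\[
F(r)\le C\kappa_0F(r')+C'(r'-r)^{-4}.
\]
Here $C$ is universal, and $C'$ depends on $\Lambda$ in case (b). For small $\kappa_0$, iteration along geometrically converging radii bounds $F(3/4)$. Since $p>8$, the derivatives of $g$ up to order three are then bounded in a parabolic H\"older norm. This proves (b), and the Schauder estimates give (a).
\end{proof}

The second lemma is a backward regularity statement in the spirit of \cite{LWZ1}. Its geometric hypotheses concern only the final time, and this is what allows us to do without \eqref{cone}.

\begin{lemma}\label{backward}
There is $\theta>0$ with the following property. Consider a flow on a compact surface with $\Ca\le\theta$ on $[t_*-r^4,t_*]$. Suppose that at time $t_*$ we have $|\Rm|\le\frac12r^{-2}$, and $\Vol B(x,\varrho)\ge\varrho^4$ for all $x$ and all $\varrho\le r$. Then $|\nabla^k\Rm|\le C_kr^{-2-k}$ at time $t_*$.
\end{lemma}

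\begin{proof}
Put $Q(t)=\max_X|\Rm|$ and $L(b)=\max_{[b,t_*]}(t-b)^{1/2}Q(t)$. By (F2) it suffices to show $L(t_*-r^4)\le1$. If this fails, then by continuity $L(b)=1$ for some $b\in(t_*-r^4,t_*)$.

By the injectivity radius estimate of \cite{CGT}, there is a universal $\ell\in(0,\frac12)$ with the following property. If $|\Rm|\le1$ and all unit balls have volume at least $1$, then all balls of radius $\varrho\le\ell$ have volume at least $4\varrho^4$.

Set $r_k=\ell^k(t_*-b)^{1/4}$ and $t_k=b+r_k^4$. We prove by induction that at time $t_k$
\begin{equation}\label{ind}
Q\le\tfrac12r_k^{-2},\qquad \Vol B(x,r_k)\ge r_k^4\quad\text{for all }x .
\end{equation}
The case $k=0$ follows from the hypothesis. Assume \eqref{ind} and rescale so that $r_k=1$. Since $Q\le(t-b)^{-1/2}$, (F2) bounds the curvature and all its derivatives on $[t_{k+1},t_k]$. In particular $\partial_tg$ is bounded there, so these metrics are uniformly equivalent and uniformly noncollapsed. Interpolating with $\|S-\bS\|_2^2\le\theta$, we find that $|\nabla^2S|+|\nabla^4S|$ tends to zero with $\theta$, uniformly in $k$.

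Consequently, for small $\theta$, the metric and $|\Rm|$ change as little as we wish on $[t_{k+1},t_k]$. This gives $Q\le\frac34$ on that interval and, by the choice of $\ell$, it gives \eqref{ind} for $k+1$. The intervals cover $(b,t_*]$, so $L(b)\le\frac34$. This is a contradiction.
\end{proof}

\subsection{The Eguchi--Hanson metric}
We begin with a general identity. Let $\Xi$ be a closed real $(1,1)$-form on a family over the punctured $s$-plane, positive on the fibres. Let $Z$ be the lift of $s\partial_s$ which is $\Xi$-orthogonal to the fibres, and let $\A=\bar\partial Z$, the derivative being taken along the fibres.

Suppose that $V$ is holomorphic, $Vs=ls$ with $l$ real, and $\iota_V\Xi=i\bar\partial h$ with $h$ real. Then $V=\nabla^{1,0}h+lZ$, where the gradient is taken in the fibre. Hence
\begin{equation}\label{KS}
\D h=-l\A,\qquad \bar Vh-|\partial h|^2=l^2|Z|_\Xi^2 .
\end{equation}

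On $\CC^3$ consider $s=w\cdot w=\sum w_j^2$ and
\[
\Psi_{EH}=\sqrt{|w|^2+|w\cdot w|}.
\]
The restriction $\omega_{EH}$ of $\dd\Psi_{EH}$ to a smooth fibre is the Ricci-flat Eguchi--Hanson metric.

On the fibre $s=1$, writing $\Psi$ for $\Psi_{EH}$, its eigenvalues with respect to the induced Euclidean metric are $1/(2\Psi)$ and $\Psi/(4|w|^2)$. Its usual radial coordinate is $\sqrt{2\Psi}$, and
\[
\Psi\ge\sqrt2,\qquad|\partial\Psi|^2=\Psi-\frac2\Psi,\qquad\Vol\{\Psi\le y\}=\pi^2(y^2-2),\qquad|\Rm|^2=\frac{384}{\Psi^6}.
\]
Since $\Delta\Psi=2$, the pointwise Bochner formula gives $|\D\Psi|^2=\Delta|\partial\Psi|^2-2=8\Psi^{-4}$, whose integral is $4\pi^2$. The Euler field has $l=2$ and $h=\Psi/2$, so $\A=-\frac14\D\Psi$ by \eqref{KS}. By scaling, on the fibre over $s$ we obtain
\begin{equation}\label{EH}
\int|\A|^2d\mu=\frac{\pi^2}4|s|,\qquad\max|\Rm|^2=\frac{48}{|s|}.
\end{equation}

\section{Linear analysis on the smoothings}

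From now on $\X$ is as in Definition \ref{def}, and $\ep=|s|^{1/4}$ is small. Unless stated otherwise, $c,C,C_k$ are positive constants depending only on the degeneration.

\subsection{The glued metrics}
By the equivariant Morse lemma, there are coordinates near $p_j$ in which $T$ acts linearly and $s$ is a quadratic form. Its null cone is uniformized by linear coordinates $z\in\CC^2$, which we choose unitary for $\omega_o(p_j)$. After a linear change of the ambient coordinates, the uniformization is
\[
w=2^{-1/2}\big(z_1^2+z_2^2,\ i(z_1^2-z_2^2),\ 2iz_1z_2\big).
\]
Thus $|w|=|z|^2$ on the cone, and $T$ acts unitarily on $w$. Multiplying $z$ by a phase, we may assume
\[
w\cdot w=c_js,\qquad c_j>0 .
\]
We rescale $s$ so that $\sum c_j=1$. These are the constants of Theorem \ref{main}.

Write $\omega_o=\Theta|_{X_0}+\dd\psi$ with $\psi$ invariant. Adding to $\Theta$ the $\dd$ of a smooth invariant function, we may assume that $\Theta$ vanishes near the nodes. The Taylor expansion of $\psi$ in $z$ is even. Its pluriharmonic part of degree at most two is affine in $w$, and can be removed in the same way. So near $p_j$
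\[
\psi=|w|+R,\qquad|\nabla_w^kR|\le C_k|w|^{2-k}.
\]
Using a homogeneous retraction onto the cone and a homogeneous cut-off, we extend $R$ to a punctured ball of $\CC^3$ with the same bounds. A partition of unity and an average over $T$ now extend $\psi$ to an invariant smooth function $\Psi^\circ$ on $\X\setminus\{p_j\}$, equal to $|w|+R$ near each node.

With invariant cut-offs $\xi_j$ equal to $1$ near $p_j$, we set on $\X\setminus X_0$
\[
\Psi=\Psi^\circ+\sum_j\xi_j\,(\Psi_{EH}-|w|),\qquad\Xi=\Theta+\dd\Psi,\qquad\ho_s=\Xi|_{X_s}.
\]
If $\theta_a$ is the moment map of $\Theta$, then $h_a=\theta_a+V_a\Psi$ is real and invariant, and $\iota_{V_a}\Xi=i\bar\partial h_a$. Note that $\theta_a$ is constant near each node.

Finally, let $\rho\le1$ be a smooth positive function on $\X\setminus\{p_j\}$, equal to $|w|^{1/2}$ near the nodes. On $X_s$ we have $\rho\ge c\ep$.

\begin{lemma}\label{est}
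For small $\ep>0$ the form $\ho_s$ is K\"ahler, and the following hold for $|a|,|b|\le1$.
\begin{itemize}
\item[(a)] Each $x\in X_s$ is the centre of a holomorphic chart of fixed size in which $\rho(x)^{-2}\ho_s$ is uniformly positive and bounded in every $C^k$. We have $\Vol\{\rho\le r\}\le Cr^4$. Away from the nodes $\ho_s\to\omega_o$ smoothly as $s\to0$, and near them $\rho^k|\nabla^k(\ho_s-\omega_{EH})|\le C_k\rho^2$.
\item[(b)] $|\Ric|\le C$ and $|S-\bS|\le C\ep^4\rho^{-4}$.
\item[(c)] $|h_a|+|\nabla h_a|+|V_bh_a|\le C$ and $\rho^k|\nabla^{k+2}h_a|\le C_k$.
\item[(d)] $|\A|\le C\ep^4\rho^{-4}$ and $\big||Z|^2_\Xi\big|\le C\ep^4\rho^{-2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x$ be near $p_j$, put $r=\rho(x)$, and dilate by $w=r^2w'$, $s=r^4s'$. On the shell $\frac12\le|w'|\le2$ the function $s'$ is a submersion. We cover the shell by finitely many holomorphic charts $(\zeta,s')$. In each of them $r^{-2}\Xi$ has the potential
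\[
U=\sqrt{|w'|^2+c_j|s'|}+r^2R_r(w'),\qquad R_r(w')=r^{-4}R(r^2w'),
\]
and $R_r$ is bounded in every $C^k$. Thus $U$ is a smooth function, with uniform bounds, of the variables $\zeta$, $s'$ and $|s'|$ regarded as independent. The same is true, with $r=1$, in finitely many charts away from the nodes. This gives (a). It gives (c) as well, since the fields $V_a$ are linear in $w$ and commute with the dilation.

The first term of $U$ is Ricci-flat on the fibres. Hence the Ricci form is $O(r^2)$ in the chart, which means $|\Ric(\ho_s)|\le C$. For the same reason, $S(\ho_s)$ is obtained by applying to $R_r$ the linearized scalar curvature operator of the chart, averaged along the segment of potentials from the first term to $U$. So $S(\ho_s)$ is a function of $(\zeta,s',|s'|)$ with bounded derivatives, and it equals the constant $S(\omega_o)$ at $s'=0$. Therefore
\[
|S(\ho_s)-S(\omega_o)|\le C|s'|=C\ep^4r^{-4},
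\]
and the same bound holds away from the nodes. The average $\bS$ does not depend on $s\neq0$. Integrating and letting $s\to0$ gives $\bS=S(\omega_o)$, which proves (b).

For (d), let $\vartheta=s'\partial_{s'}$. In the chart, with indices referring to $\zeta$,
\[
Z=\vartheta-U^{l\bar k}(\vartheta U_{\bar k})\,\partial_l,\qquad
r^{-2}|Z|_\Xi^2=\vartheta\bar\vartheta U-U^{l\bar k}(\vartheta U_{\bar k})(\bar\vartheta U_l).
\]
Applying $\vartheta$ or $\bar\vartheta$ to a smooth function of $(\zeta,s',|s'|)$ produces a function of the same kind which is $O(|s'|)$. This proves (d).
\end{proof}

The volume bound gives $\int\rho^{-p}d\mu\le C\ep^{4-p}$ for $p>4$, and $\int\rho^{-4}d\mu\le C|\log\ep|$. In particular, for the metric $\ho_s$,
\begin{equation}\label{norms}
\|S-\bS\|_2+\|\D h_a\|_2\le C\ep^2,\qquad\|S-\bS\|_{4/3}\le C\ep^3 .
\end{equation}

We now bring these metrics back to $X$. For $\tau\in\mathfrak t$ with $\chi(\tau)$ large, put
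\[
\ho_\tau=\lambda_\tau^*\ho_s\in\Omega,\qquad s=\ep^4=e^{-\chi(\tau)} .
\]
We keep the names $h_a$ and $\rho$ for the pulled back functions. Writing $\partial_a$ for the derivative with respect to $\tau$ in the direction $a$, we have
\[
\partial_a\ho_\tau=\dd h_a,\qquad\partial_bh_a=\bar V_bh_a .
\]
By Lemma \ref{est}(c),
\begin{equation}\label{slow}
\rho^k|\nabla^k(\ho_\tau-\ho_{\tau'})|\le C_k|\tau-\tau'|\qquad\text{if }|\tau-\tau'|\le1 .
\end{equation}

\subsection{The K-energy of the glued metrics}

\begin{prop}\label{energy}
The function $m(\tau)=\M(\ho_\tau)$ depends only on $\chi(\tau)$. It has a finite limit $m_\infty$ as $\ep\to0$, and
\[
m-m_\infty=\pi^2\ep^4(1+o(1)),\qquad dm=-\pi^2\ep^4(1+o(1))\,\chi .
\]
\end{prop}

\begin{proof}
By Lemma \ref{est}, $\partial_am=-\int h_a(S-\bS)d\mu=O(\ep^4|\log\ep|)$. If $\chi(a)=0$, then $V_a$ is tangent to $X$ and $\partial_am$ is its Futaki invariant. This does not depend on $\tau$, so it vanishes. Thus $m=f(\chi(\tau))$, with $f'(x)\to0$ as $x\to\infty$.

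Choose $a$ with $\chi(a)=1$, so that $V_as=-2s$. From \eqref{var} and \eqref{KS},
\[
f''=\|\D h_a\|_2^2-\int(S-\bS)\big(\partial_ah_a-|\partial h_a|^2\big)d\mu
=4\|\A\|_2^2-4\int(S-\bS)|Z|_\Xi^2\,d\mu .
\]
The last integral is $O(\ep^8\int\rho^{-6}d\mu)=O(\ep^6)$.

For fixed $L$, the region $\rho\ge L\ep$ contributes at most $CL^{-4}\ep^4$ to $\|\A\|_2^2$. On the region $\rho\le L\ep$ near $p_j$, the term $r^2R_r$ of the potential $U$ tends to zero with all its derivatives. So after rescaling, $\A$ converges there to its Eguchi--Hanson counterpart. Letting $\ep\to0$ and then $L\to\infty$, we deduce from \eqref{EH} that
\[
4\|\A\|_2^2=\pi^2\sum_jc_j\,\ep^4\,(1+o(1)).
\]
Hence $f''(x)=\pi^2e^{-x}(1+o(1))$, and we integrate twice from infinity.
\end{proof}

\subsection{The linearized operator}
Let $\|v\|_*$ be the $W^{2,2}$ norm for $\ho_\tau$. These metrics have fixed volume, bounded diameter and bounded Ricci curvature, so they satisfy a uniform Sobolev inequality \cite{Ga}. Together with the Bochner formulas, this gives
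\begin{equation}\label{sob}
\|v\|_4+\|\partial v\|_4\le C\|v\|_*,\qquad
\|v\|_*\le C(\|\Delta v\|_2+\|v\|_2)\le C'(\|\D v\|_2+\|v\|_2).
\end{equation}

\begin{prop}\label{coercive}
If $\ep$ is small and the real function $v$ is $L^2(\ho_\tau)$-orthogonal to $1$ and to all the $h_a$, then
\[
\|v\|_*\le C\|\D v\|_2\le C'\|\Delta v\|_2 .
\]
\end{prop}

\begin{proof}
Suppose that the first inequality fails. By \eqref{sob} there are $\ep_k\to0$ and functions $v_k$, satisfying the orthogonality conditions, with $\|v_k\|_2=1$, $\|v_k\|_*\le C$ and $\|\D v_k\|_2\to0$. A subsequence converges on the regular part of $X_0$, weakly in $W^{2,2}_{loc}$, to a function $v$ with $\D v=0$.

The $L^4$ bound prevents any loss of $L^2$ norm at the nodes. So $\|v\|_2=1$, and $v$ is orthogonal to the constants and to the Killing potentials of $T$. By Hartogs' theorem the holomorphic field $\nabla^{1,0}v$ extends over the nodes in the uniformizing charts. Hence $v$ is a smooth Killing potential of $\omega_o$, contradicting Definition \ref{def}(iii).

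For the second inequality, \eqref{boch} gives $\|\D v\|_2^2\le\|\Delta v\|_2^2+C\|v\|_2\|\Delta v\|_2$, and we apply the first.
\end{proof}

\section{Nonlinear analysis}

Fix small constants $\kappa\ll\kappa_0$ and $\ep_0$, whose size is dictated by the proofs of the next two lemmas. We call
\[
\omega=\ho_\tau+A,\qquad A=\dd\phi,
\]
an \emph{admissible decomposition} if $\ep<\ep_0$, $\sup|A|<\kappa$, and $\phi$ is $L^2(\ho_\tau)$-orthogonal to $1$ and to all the $h_a$. Norms and covariant derivatives refer to $\ho_\tau$, while $\Ca$ refers to $\omega$. We put
\[
N=\|\phi\|_*,\qquad E=\M(\omega)-m(\tau),\qquad[A]_k=\max_{j\le k}\,\sup_X\,\ep^j|\nabla^jA| .
\]
Proposition \ref{coercive} shows that $N\le C\kappa$. By Lemma \ref{est}(a) and interpolation on balls of radius $c\ep$,
\begin{equation}\label{interp}
[A]_k\le C(\Lambda)\,(N/\ep^2)^{1/(k+3)}\qquad\text{if }[A]_{k+1}\le\Lambda,\quad N\le\ep^2,\quad k\le2 .
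\end{equation}

\subsection{The K-energy near the glued metrics}

\begin{lemma}\label{expand}
For an admissible decomposition and $|a|\le1$,
\begin{gather}
cN^2-C\ep^6\le E\le C(N^2+\ep^6),\qquad N\le C(\Ca^{1/2}+\ep^3),\label{EN}\\
|d\M_\omega(h_a)-\partial_am|\le C(\ep^2N+N^2).\label{proj}
\end{gather}
\end{lemma}

\begin{proof}
Write $\ho=\ho_\tau$ and $F=\log(\omega^2/\ho^2)$, so that $F=\Delta\phi+O(|A|^2)$. Since $S(\omega)\,\omega^2/2=(\Ric(\ho)-\dd F)\wedge\omega$, we have
\[
d\M_\omega(v)=\int F\,\dd v\wedge\omega-\int v\Big(\Ric(\ho)\wedge\omega-\frac{\bS}2\,\omega^2\Big).
\]
We expand in $A$, integrate the linear terms by parts and use \eqref{boch}. The result is
\begin{align*}
d\M_\omega(v)-d\M_{\ho}(v)={}&\int\Big(\langle\D\phi,\D v\rangle+(S(\ho)-\bS)\langle\partial\phi,\partial v\rangle\Big)d\hat\mu\\
&+O\Big(\int(|v|+|\partial\bar\partial v|)\,|A|^2d\hat\mu\Big).
\end{align*}
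With $v=h_a$, this gives \eqref{proj} by \eqref{norms} and Lemma \ref{est}(c).

With $v=\phi$, the remainder is $O(\kappa N^2)$. By \eqref{norms} and \eqref{sob}, the term containing $S(\ho)-\bS$ is $O(\ep^2N^2)$, and $d\M_{\ho}(\phi)=O(\ep^3N)$. For small $\kappa$ and $\ep_0$, Proposition \ref{coercive} then yields
\[
cN^2-C\ep^3N\le d\M_\omega(\phi)\le CN^2+C\ep^3N .
\]
As $d\M_\omega(\phi)\le C\Ca^{1/2}N$, we obtain the bound on $N$. Applying the same inequalities to $\sigma\phi$, dividing by $\sigma$ and integrating over $\sigma\in[0,1]$, we obtain the bounds on $E$.
\end{proof}

\subsection{The evolution of the gluing parameter}

\begin{lemma}\label{mod}
Consider a smooth path of metrics with $\omega'=\dd u$. An admissible decomposition of its initial point continues smoothly along the path for as long as $\ep<\ep_0$ and $\sup|A|<\kappa$, and
\[
|\tau'|\le C\|u\|_2 .
\]
Along the Calabi flow, $|\dot\tau|\le C\Ca^{1/2}$ and
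\begin{equation}\label{ode}
\frac d{dt}\chi(\tau)=\pi^2|\chi|^2\ep^4(1+o(1))+O\big(\ep^2N+N^2+\Ca^{1/2}N\big),
\end{equation}
where $o(1)$ tends to zero with $\ep+N$.
\end{lemma}

\begin{proof}
Let $\phi$ be the potential of $\omega-\ho_\tau$ of mean zero, and let $\tilde h_a$ be $h_a$ minus its mean. Then
\[
\Big(\int\phi\,\tilde h_a\,d\hat\mu\Big)'=\int(u-h_{\tau'})\tilde h_a\,d\hat\mu+\int\phi\,\big(\partial_{\tau'}\tilde h_a+\tilde h_a\Delta h_{\tau'}\big)d\hat\mu .
\]
Take $a$ in an orthonormal basis of $\mathfrak t$. The Gram matrix of the $\tilde h_a$ tends to the identity as $\ep\to0$, and the last integral is $O(N|\tau'|)$ by Lemma \ref{est}(c). So the orthogonality conditions are preserved by the solution of a smooth ordinary differential equation of the form
\[
\big(\mathrm{Id}+o(1)+O(N)\big)\,\tau'=\Big(\int u\,\tilde h_a\,d\hat\mu\Big)_a .
\]
This proves the first assertion.

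For the flow we have $u=S(\omega)-\bS$. The volume forms of $\omega$ and $\ho_\tau$ differ by a factor $1+O(|A|)$, so the right hand side equals $-d\M_\omega(h_a)+O(\Ca^{1/2}N)$. Now \eqref{proj} and Proposition \ref{energy} give \eqref{ode}.
\end{proof}

\subsection{Flows starting near the glued metrics}

\begin{prop}\label{stab}
For every $\Lambda$ there is $\delta>0$ with the following property. Suppose that at some time $t_0$ a Calabi flow in $\Omega$ has an admissible decomposition with
\[
\ep\le\delta,\qquad N\le\delta\ep^2,\qquad\Ca\le\delta,\qquad[A]_4\le\Lambda .
\]
Then the decomposition continues for all $t\ge t_0$. As $t\to\infty$,
\begin{gather}
t\,\ep^4\to\frac1{\pi^2|\chi|^2},\qquad\sup_X\rho^k|\nabla^kA|\to0\quad\text{for every }k,\label{asy1}\\
t\,(\M(\omega(t))-m_\infty)\to|\chi|^{-2},\qquad t^2\Ca\to|\chi|^{-2}.\label{asy2}
\end{gather}
\end{prop}

\begin{proof}
Let $[t_0,t_1)$ be the maximal interval provided by Lemma \ref{mod}. On it $\Ca\le\delta$, so $|\dot\tau|\le C\delta^{1/2}$.

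\emph{Step 1: the scale stays small.} We may assume that $\ep_0$ is so small that Proposition \ref{energy} and \eqref{EN} give $\M(\omega)-m_\infty\ge\ep^4$. At time $t_0$ the left hand side is at most $C\delta^4$, and it decreases. Hence $\ep\le C\delta$ on $[t_0,t_1)$.

\emph{Step 2: the energy inequality.} By \eqref{EN}, for a suitable constant $C_1$ the function $e=E+C_1\ep^6$ satisfies
\[
c(N^2+\ep^6)\le e\le C(N^2+\ep^6)\le C'(\Ca+\ep^6).
\]
We have $\dot E=-\Ca-dm(\dot\tau)$, where $|dm|\le C\ep^4$ and $|\dot\tau|\le C\Ca^{1/2}$. Therefore
\begin{equation}\label{lyap}
\dot e\le-\Ca+C\ep^4\Ca^{1/2}\le-\tfrac14\Ca-2ce+C\ep^6 .
\end{equation}
Since $|\dot\ep|\le C\delta^{1/2}\ep$, it follows that for small $\delta$
\begin{equation}\label{ratio}
\frac d{dt}\frac e{\ep^k}\le-c\,\frac e{\ep^k}+C\ep^{6-k},\qquad k=4,6 .
\end{equation}
With $k=4$ this gives $e\le C\delta^2\ep^4$. Thus $N\le C\delta\ep^2$ on $[t_0,t_1)$.

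\emph{Step 3: the pointwise bound.} Fix $x\in X$ and $t<t_1$, and put $r=c\,\ep(t)$ with $c$ small. Consider a ball of radius $r$ about $x$, over the time interval $[t-r^4,t]\cap[t_0,t]$. By Lemma \ref{est}(a), \eqref{slow} and $|A|<\kappa$, there are holomorphic coordinates in which the rescaled flow stays within $\kappa_0$ of the flat metric.

We apply Lemma \ref{forward}(a) if $t-r^4\ge t_0$, and Lemma \ref{forward}(b) otherwise. In both cases $[A]_1\le C(\Lambda)$. By \eqref{interp} and Step 2,
\[
\sup|A|\le C(\Lambda)\,\delta^{1/3}<\kappa/2
\]
for small $\delta$. Together with Step 1, this shows that $t_1=\infty$.

\emph{Step 4: asymptotics.} By \eqref{ratio} with $k=6$, we have $e\le C\ep^6$ for large $t$, and so $N\le C\ep^3$. Integrating \eqref{lyap} over $[t-1,t]$ and using the monotonicity of $\Ca$, we get $\Ca\le C\ep^6$. The last term of \eqref{ode} is therefore $O(\ep^5)$. As $\ep^{-4}=e^{\chi(\tau)}$, we obtain
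\[
\frac d{dt}\,\ep^{-4}=\pi^2|\chi|^2(1+o(1)),
\]
where $o(1)$ tends to zero with $\ep$. For small $\delta$ the right hand side is bounded below by a positive constant. So $\ep\to0$, and the first limit in \eqref{asy1} follows.

By \eqref{interp}, $\sup|A|\to0$. Since $\dot\tau\to0$, for large $t$ we can repeat Step 3 with $r=c\rho(x)$. Lemma \ref{forward}(a) then bounds $\rho^k|\nabla^kA|$ for every $k$, and interpolation gives the second limit in \eqref{asy1}.

Finally, $\M(\omega)-m_\infty=\pi^2\ep^4(1+o(1))$ because $E=O(\ep^6)$. This is the first limit in \eqref{asy2}. The second follows from it, since $\M(\omega(t))-m_\infty=\int_t^\infty\Ca$ and $\Ca$ is monotone.
\end{proof}

\section{Arbitrary initial data}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\omega^0(t)$ be the flow starting from a glued metric $\ho_\tau$ with $\ep$ very small. Initially $\phi=0$ and $\Ca\le C\ep^4$, so Proposition \ref{stab} applies to it.

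Let $\omega^1(t)$ be any other flow in $\Omega$. By (F1), the segment joining the two initial metrics generates a family of flows $\omega^\sigma(t)$, defined for all time. We show that $\omega^1(t_*)$ satisfies the hypotheses of Proposition \ref{stab} when $t_*$ is large. In this proof $C'$ denotes constants that may depend on the segment, but not on $t_*$ or $\sigma$.

By \eqref{asy2} and Lemma \ref{compare},
\begin{equation}\label{small}
\Ca(\omega^\sigma(t))\le C't^{-2}\log t\qquad\text{for }t\ge2 .
\end{equation}
By \eqref{asy1}, the decomposition of $\omega^0(t_*)$ has $[A]_2<\kappa/2$ for large $t_*$. Using Lemma \ref{mod}, we continue it along the path $\sigma\mapsto\omega^\sigma(t_*)$, on the maximal interval where $\ep<\ep_0$ and $[A]_2<\kappa$. We make three observations on this interval.

First, Lemmas \ref{compare} and \ref{mod} give $|\partial_\sigma\tau|\le C'$. Comparing with $\sigma=0$, we get
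\[
(C't_*)^{-1}\le\ep^4\le C't_*^{-1}.
\]

Second, \eqref{EN} and \eqref{small} give
\[
N\le C'\big(t_*^{-1}\sqrt{\log t_*}+\ep^3\big)\le C'\ep^3 .
\]

Third, since $[A]_2<\kappa$, the metric $\omega^\sigma(t_*)$ satisfies the curvature and volume hypotheses of Lemma \ref{backward} with $r=c\ep$. The energy hypothesis holds for large $t_*$, by \eqref{small}. Hence
\[
|\nabla^k\Rm(\omega^\sigma(t_*))|\le C_k\ep^{-2-k}.
\]
In holomorphic charts of size $c\ep$ the rescaled metric is bounded in $C^2$, and it solves
\[
g^{a\bar b}\partial_a\partial_{\bar b}g_{j\bar k}=-R_{j\bar k}+g^{a\bar b}g^{c\bar d}\,\partial_ag_{j\bar d}\,\partial_{\bar b}g_{c\bar k}.
\]
Elliptic regularity therefore gives $[A]_4\le\Lambda$, where $\Lambda$ depends only on the degeneration.

By \eqref{interp}, we conclude that $[A]_2\le C'\ep^{1/5}$. For large $t_*$ we thus have $\ep<\ep_0/2$ and $[A]_2<\kappa/2$ on the whole maximal interval, which must then be $[0,1]$. At $\sigma=1$ we have $[A]_4\le\Lambda$, while $\ep$, $N/\ep^2$ and $\Ca$ tend to zero as $t_*\to\infty$. So Proposition \ref{stab} applies, and $\omega^1(t)$ satisfies \eqref{asy1} and \eqref{asy2}.

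It remains to read off the statements. The map $\lambda_{\tau(t)}$ identifies $X$ with the fibre over $s=\ep^4\to0$. By \eqref{asy1}, it identifies $\omega^1(t)$ with a metric whose difference from $\ho_s$ tends to zero, with all derivatives, at the scale $\rho$. Each component of $\{\rho\le r\}$ has diameter $O(r)$, so Lemma \ref{est}(a) gives (1).

The same lemma shows that near $p_j$ the metrics $\ep^{-2}\omega^1(t)$ converge to the Eguchi--Hanson metric of $\{w\cdot w=c_j\}$, and that $|\Rm|\le C\rho^{-2}$ everywhere. By \eqref{EH},
\[
\ep^4\max|\Rm|^2\to48/\min_jc_j,
\]
and \eqref{asy1} gives (2).

Finally, along every flow $\M$ decreases to $m_\infty$. Hence $m_\infty=\inf\M$, and \eqref{asy2} is (3).
\end{proof}

\section{Examples}

We prove Theorem \ref{example} by letting $q_3$ and $q_4$ collide along their line.

\subsection{The family}
Let $(z_1,z_2)$ be affine coordinates on $\PP^2$, and let $q_1,q_2$ be the points at infinity of the $z_1$-axis and the $z_2$-axis. Let $Y$ be the blow-up of $\PP^2$ at $q_1$ and $q_2$. We define $\X$ as the blow-up of $Y\times\CC$ along the smooth curve
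\[
\{z_2=0,\ z_1^2=s\},
\]
and denote its exceptional divisor by $\mathcal E$. The action $(z_1,z_2,s)\mapsto(t_1z_1,t_2z_2,t_1^2s)$ of $(\CC^*)^2$ lifts to $\X$.

For $s\ne0$ the fibre is the blow-up of $Y$ at $(\pm\sqrt s,0)$, which is the surface $X$ of Theorem \ref{example}. In the chart $z_1^2-s=z_2u$ we have $s=z_1^2-z_2u$, and in the other chart $s$ is a submersion. So $s$ has exactly one critical point, and it is nondegenerate. This is condition (i) of Definition \ref{def}.

The central fibre $X_0$ is the toric surface obtained by blowing up the ideal $(z_1^2,z_2)$ in $Y$. The identity component of its automorphism group acts on the minimal resolution and preserves every negative curve. It therefore descends to $\PP^2$ and fixes $q_1$, $q_2$ and the origin, so it is $(\CC^*)^2$. Condition (iii) then holds for any toric K\"ahler metric.

Let $\Theta$ represent $2\pi(H-\beta E_1-\gamma E_2-\alpha\mathcal E)$. We take it to be a real combination of curvature forms of invariant Hermitian metrics on equivariant line bundles, so that it has a moment map. Its class restricts to $\Omega_\alpha$ on $X$. On $X_0$ it restricts to the K\"ahler class with moment polygon
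\[
P=\{x\ge0,\ y\ge0,\ x+y\le1,\ x\le1-\beta,\ y\le1-\gamma,\ x+2y\ge2\alpha\}.
\]

\subsection{The metric on the central fibre}
Let $d\nu$ be the lattice length on $\partial P$, and put
\[
\mathcal L(f)=\int_{\partial P}f\,d\nu-B\int_Pf\,dx\,dy,\qquad B=\nu(\partial P)/\mathrm{Area}(P).
\]
We use Donaldson's theorem \cite[Theorem 1]{D2}: if $\mathcal L$ vanishes on affine functions and is positive on all other continuous convex functions, then Abreu's equation with constant right hand side has a solution with Guillemin boundary conditions. For our polygon such a solution is a toric cscK orbifold metric in the class of $P$ \cite{Ab}.

Summing over the six edges, we find
\[
\nu(\partial P)=3-2\alpha-\beta-\gamma,\qquad\int_{\partial P}x\,d\nu=1-\beta-\alpha^2,\qquad\int_{\partial P}y\,d\nu=1-\gamma .
\]
The barycentre of $P$ is $b=(\frac13,\frac13)$, up to terms of second order in $(\alpha,\beta,\gamma)$. So the difference between the barycentres of $\partial P$ and $P$ is a rational function of the parameters with linear part
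\[
\tfrac19\,(2\alpha-2\beta+\gamma,\ 2\alpha+\beta-2\gamma).
\]
By the implicit function theorem it vanishes for suitable $\beta,\gamma=2\alpha+O(\alpha^2)$. With this choice $\mathcal L$ vanishes on affine functions, and $B=6+O(\alpha)$.

Now let $f$ be convex and not affine. Subtracting an affine function, we may assume $f\ge f(b)=0$, and then $\int_{\partial P}f\,d\nu>0$. As in \cite{ZZ}, we cut $P$ into the triangles $P_F$ with vertex $b$ and base an edge $F$.

The three long edges lie at lattice distance $\frac13$ from $b$. Convexity along the rays from $b$ gives
\[
\int_{P_F}f\le\frac19\int_Ff\,d\nu .
\]

For the three short edges, each horizontal chord of $P_F$ has length $O(\alpha)$. On a horizontal chord of $P$, the function $f$ is at most the sum of its values at the two endpoints. Since $|dy|\le d\nu$ on $\partial P$, we get
\[
\int_{P_F}f\le C\alpha\int_{\partial P}f\,d\nu .
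\]

Adding the six estimates,
\[
\mathcal L(f)\ge\Big(\frac13-C\alpha\Big)\int_{\partial P}f\,d\nu>0
\]
for small $\alpha$. Hence $\omega_o$ exists and condition (ii) holds. The class $\Omega_\alpha$ is K\"ahler by Lemma \ref{est}, and Theorem \ref{main} applies.

\subsection{The rate}
The fields $z_1\partial_{z_1}$ and $z_2\partial_{z_2}$ have Killing potentials $x$ and $y$, and $\chi$ takes on them the values $-1$ and $0$. The volume form pushes forward to $4\pi^2dx\,dy$. Up to $O(\alpha)$, the Gram matrix of the normalized potentials is therefore that of the standard triangle,
\[
\frac{4\pi^2}{72}\begin{pmatrix}2&-1\\-1&2\end{pmatrix}.
\]
So $|\chi|^2=12/\pi^2+O(\alpha)$ and $48\pi^2|\chi|^2=576+O(\alpha)$. This completes the proof of Theorem \ref{example}. \qed

\begin{remark}
Here $c_1(X)^2=5$, while $(c_1(X)\cdot\Omega_\alpha)^2/\Omega_\alpha^2\to9$ as $\alpha\to0$. So $\Omega_\alpha$ lies outside the controlled cone \eqref{cone} for small $\alpha$. It contains no extremal metric, since the flow starting from one would have constant Calabi energy.
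\end{remark}

\end{document}
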